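\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\newtheorem{predl}{Proposition}[section]
\newtheorem{thrm}[predl]{Theorem}
\newtheorem{lemma}[predl]{Lemma}
\newtheorem{cor}[predl]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{C}\mathbf{P}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ct}{\mathbin{\lrcorner}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\refname}{Bibliography}

\begin{document}

\title[Non-algebraic deformations]{Non-algebraic deformations of K\"ahler manifolds with semiample canonical bundle}
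\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with semiample canonical bundle, for instance a flat one. We compute the smallest algebraic dimension of a K\"ahler deformation of $X$. In particular, $X$ has a non-algebraic K\"ahler deformation if and only if it carries a holomorphic $2$-form which does not come from the base of its Iitaka fibration. This extends and sharpens a theorem of Rogov on flat manifolds.

The minimum is attained in an explicit family whose algebraic fibres form a countable dense set. Hence $X$ is also a limit of projective manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

The {\it algebraic dimension} $a(X)$ of a compact complex manifold is the transcendence degree of its field of meromorphic functions. By Moishezon's theorem, a compact K\"ahler manifold is {\it algebraic}, that is, projective, exactly when $a(X)=\dim X$. The algebraic dimension varies in families, as tori and K3 surfaces show, and one would like to know how small it can become.

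Rogov \cite[Theorem 2.1]{Rog} proved that a compact flat K\"ahler manifold with a non-zero holomorphic $2$-form lies in a family of flat manifolds over $\CP^1$ with at most countably many algebraic fibres. So a flat manifold has non-algebraic deformations if and only if $h^{2,0}\neq0$. The twistor families of irreducible hyperk\"ahler manifolds behave similarly \cite{Fuj87}, and elliptic surfaces with $p_g>0$ have non-algebraic deformations by the work of Kodaira \cite{Kod}. On the other hand, small deformations of a projective manifold of general type are projective, whatever $h^{2,0}$ may be \cite{Kol}.

In this article we treat all compact K\"ahler manifolds $X$ with semiample canonical bundle. Let $f\colon X\to B$ be the Iitaka fibration, so that $\dim B$ is the Kodaira dimension $\kappa(X)$. Call an irreducible subvariety of $X$ {\it null} if it lies in a fibre of $f$ and its tangent spaces at smooth points lie in the kernel of every holomorphic $2$-form on $X$. Let $c(X)$ be the largest dimension of a null subvariety through a very general point. Theorem~\ref{main} shows that
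\[
\min\{a(X')\ |\ X' \text{ is a K\"ahler deformation of } X\}=\kappa(X)+c(X).
\]
Even for flat manifolds this is stronger than Rogov's theorem. We get a family over $\CP^1$ whose very general fibre has the least possible algebraic dimension, and for $h^{2,0}\geq2$ it has at most two algebraic fibres.

The same construction bears on the Kodaira problem. Voisin \cite{Voi04} found compact K\"ahler manifolds with no algebraic deformations, but Campana and Peternell conjectured that minimal models always have arbitrarily small ones (see \cite{BGL}). This is known for $c_1=0$, also in the singular case \cite{Cao,CD,BGL}, for threefolds, and in algebraic dimension $\dim X-1$ \cite{Lin1,Lin2}. We prove it for smooth minimal models with semiample canonical bundle, in every dimension. Singular minimal models are not treated here.

The abundance conjecture predicts that a nef canonical bundle is semiample. A proof for projective varieties has been announced in \cite{OA}. Granting it, our results apply to every projective manifold with nef canonical bundle. None of our proofs uses it.

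Our family combines two known operations. The first rotates the complex structure in the symplectic directions, as in \cite{Rog} (compare \cite{Hit,BGL}). To find these directions we use a device of Druel, Pereira, Pym and Touzet \cite{DPPT}. The second reglues a fibration by vertical flows, as in \cite{Kod,CHL,AR}. Takegoshi's harmonic theory \cite{Tak} will show that together they account for all $2$-forms not coming from $B$. The position of $2$-forms relative to the Iitaka fibration was studied for threefolds in \cite{CP}.

The rest of this section collects preliminaries. In Section~\ref{main section} we state the main theorem, construct the family, study its fibres and prove the lower bound. In Section~\ref{examples} we compute $c(X)$ for flat manifolds and show that the theorem is sharp in several respects.

\subsection{Ricci-flat K\"ahler manifolds}\label{ricci}

Let $(F,\omega)$ be a compact Ricci-flat K\"ahler manifold of dimension $m$. We use the following facts (see \cite{Beau}). Holomorphic tensors on $F$ are parallel. There is a finite \'etale Galois cover
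\begin{equation}\label{BB}
\widetilde F=A\times M_1\times\dots\times M_N,
\end{equation}
a product of K\"ahler manifolds, where $A$ is a flat torus and each $M_i$ is simply connected with irreducible holonomy $\operatorname{SU}$ or $\operatorname{Sp}$. We write $V=H_1(A,\R)=T_0A$. Every parallel subbundle of $T_{\widetilde F}$ has the form $V'\oplus\bigoplus_{i\in I}T_{M_i}$ with $V'\subset V$ a complex subspace. Its leaves are compact if and only if $V'$ is rational.

We have $H^2(\widetilde F)=H^2(A)\oplus\bigoplus H^2(M_i)$. For a class $\alpha$ on $F$ we denote by $\alpha_A\in\Lambda^2V^*$ the first component of its pull-back. Also $H^1(T_{\widetilde F})=H^1(T_A)\oplus\bigoplus H^1(T_{M_i})$, and the factors have unobstructed deformations. So the decomposition \eqref{BB} extends to any small deformation of $F$.

For $\alpha\in H^{1,1}(F,\R)$, let $\alpha^\sharp$ be the $L^2$-projection of a representative of $\alpha$ to the space of parallel forms. Then $\int\alpha\wedge\psi=\int\alpha^\sharp\wedge\psi$ for every parallel form $\psi$. On $\widetilde F$, the form $\alpha^\sharp$ is $\alpha_A$ plus a combination of the K\"ahler forms of the $M_i$. A bivector $\pi$ gives a map $\pi\circ\omega\colon T^{0,1}\to\Omega^{1,0}\to T^{1,0}$, which we view as a $(0,1)$-form with values in $T_F$.

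\begin{lemma}\label{parallel}
\begin{itemize}
\item[(1)] If $\alpha$ is K\"ahler, then $\alpha^\sharp>0$. If $\alpha=c_1(L)$ and $H^0(F,L)\ne0$, then $\alpha^\sharp\geq0$, and ratios of sections of powers of $L$ are constant along $\Ker\alpha^\sharp$.
\item[(2)] Let $\alpha^\sharp\geq0$, and let $\pi$ be a holomorphic bivector with $(\pi\circ\omega)\ct\alpha=0$ in $H^2(F,\cO)$. Then $\im\pi\subset\Ker\alpha^\sharp$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The eigenvalues $\lambda$ of $\alpha^\sharp$ are constant and its eigenbundles are parallel. Let $\omega_\lambda$ be the component of $\omega$ along an eigenbundle. The form $*\omega_\lambda$ is parallel and semipositive, and $\int\alpha\wedge*\omega_\lambda$ is a positive multiple of $\lambda$. This gives the signs. The restriction of $*\omega_0$ to a divisor is its volume form times $|\nu|^2$, where $\nu$ is the restriction of the unit conormal to $\Ker\alpha^\sharp$. So every divisor in every $|jL|$ is tangent to $\Ker\alpha^\sharp$. Apply this to the members of a pencil.

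(2) Harmonic $(0,2)$-forms are parallel, so the hypothesis gives $(\pi\circ\omega)\ct\alpha^\sharp=0$. In a unitary frame which diagonalises $\alpha^\sharp$, this reads $(\lambda_i+\lambda_j)\pi^{ij}=0$.
\end{proof}

\subsection{Fibrations and families}

Let $g\colon X\dashrightarrow Y$ be a dominant meromorphic map of compact K\"ahler manifolds with connected general fibre $N$ of dimension $l$. Given a K\"ahler form $\omega$ on $X$, put
\begin{equation}\label{projector}
P_g\sigma=\Big(\int_N\omega^l\Big)^{-1}g^*g_*(\sigma\wedge\omega^l),\qquad\sigma\in H^0(X,\Omega^2).
\end{equation}
The direct image, computed on a resolution of $g$, is a closed $(2,0)$-current, hence a holomorphic form. So $P_g$ is a projector onto $g^*H^0(Y,\Omega^2)$. This space consists exactly of the forms whose kernel contains the tangent spaces of general fibres. Indeed, such a form is closed, hence a pull-back near a general fibre, hence fixed by $P_g$.

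The next lemma is a variant of a known projectivity criterion (compare \cite{Cam}).

\begin{lemma}\label{projectivity}
Let $u\colon Y\dashrightarrow Z$ be a dominant meromorphic map from a compact K\"ahler manifold to a projective manifold. Suppose that $\gamma=\omega+u^*(\sigma+\bar\sigma)$ is rational, for a K\"ahler class $\omega$ and some $\sigma\in H^0(Z,\Omega^2)$. Then $Y$ is projective.
\end{lemma}
\begin{proof}
We may assume that $u$ is holomorphic. To see this, blow up $Y$, subtract a small rational combination of exceptional divisors from $\omega$, and use Moishezon's theorem at the end. Let $l=\dim Y-\dim Z$. Then $v=u_*\omega^l=u_*\gamma^l$ is a positive rational number, and
\[
u_*\gamma^{l+1}=u_*\omega^{l+1}+(l+1)v(\sigma+\bar\sigma).
\]
So the rational class $\gamma-u^*u_*\gamma^{l+1}/((l+1)v)$ equals $\omega-u^*\delta$ with $\delta\in H^{1,1}(Z,\R)$. Adding the pull-back of a large ample class gives a rational K\"ahler class.
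\end{proof}

A {\it family} is a proper holomorphic submersion $\cX\to S$ with connected fibres $X_s$ over a connected manifold. We call it {\it K\"ahler} if all its fibres are K\"ahler. Consider a K\"ahler family over a simply connected base. Each $\alpha\in H^2(X_0,\R)$ defines a holomorphic section $\alpha^{0,2}$ of the bundle with fibres $H^2(X_s,\cO)$. At a zero, its derivative is, up to sign, the contraction of $\alpha$ with the Kodaira--Spencer class \cite{Voi02}.

For $\alpha\in H^2(X_0,\Z)$, let $S(\alpha,l)$ be the set of $s$ for which $X_s$ carries a line bundle $L$ with $c_1(L)=\alpha$ and $h^0(L^j)\geq\binom{j+l}{l}$ for all $j\geq1$. The following is classical (compare \cite{LS}).

\begin{lemma}\label{semicontinuity}
The sets $S(\alpha,l)$ are analytic, and $a(X_s)\geq l$ if and only if $s\in\bigcup_\alpha S(\alpha,l)$.
\end{lemma}
\begin{proof}
Over the zero set of $\alpha^{0,2}$, the line bundles of class $\alpha$ form a proper family of tori, which locally carries a Poincar\'e bundle. The first claim follows from the semicontinuity and proper mapping theorems. If $s\in S(\alpha,l)$, then $a(X_s)\ge\kappa(L)\geq l$. Conversely, take for $L$ the bundle of a common polar divisor of $l$ algebraically independent functions.
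\end{proof}

We also need three published results.
\begin{itemize}
\item {\it Levine's theorem} \cite{Lev}. If $X_0$ is K\"ahler and $|jK_{X_0}|$ has no base points, then $h^0(jK_{X_s})$ is constant for $s$ near $0$.
\item {\it The invariant cycle theorem} \cite[4.1.1]{Del}. Let $X$ be a compact K\"ahler manifold, and let $f\colon X\to B$ be a surjection which is a submersion over a smooth dense Zariski open set $B^\circ$. Then every section of $R^2f_*\R$ over $B^\circ$ comes from $H^2(X,\R)$. (Deligne's proof applies unchanged in the K\"ahler setting.)
\item {\it Fujiki's theorem} \cite{Fuj82}. The reduced irreducible components of the Douady space of a compact K\"ahler manifold are compact and of class $\mathcal C$, that is, bimeromorphic to K\"ahler manifolds.
\end{itemize}

\section{Deformations of manifolds with semiample canonical bundle}\label{main section}

Let $f\colon X\to B$ be as in the Introduction. A holomorphic $2$-form on $X$ is {\it horizontal} if it is pulled back from a resolution $\hat B$ of $B$. Let $d$ be the codimension of the space of horizontal forms in $H^0(X,\Omega^2)$. Let $r\le d$ be the rank of the restriction of $2$-forms to a general fibre of $f$. If $\kappa(X)=0$, then $r=d=h^{2,0}(X)$.

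\begin{thrm}\label{main}
Let $X$ be a compact K\"ahler manifold with semiample canonical bundle.
\begin{itemize}
\item[(1)] In any K\"ahler family containing $X$, every fibre has algebraic dimension at least $\kappa(X)+c(X)$.
\item[(2)] There is a K\"ahler family over a ball $S\subset\C^d$, with $X_0\simeq X$, such that $a(X_s)=\kappa(X)+c(X)$ for very general $s$. The set of $s$ with $X_s$ algebraic is at most countable and is dense in $S$.
\item[(3)] If $r\geq1$, there is a family over $\CP^1$, with $X_0\simeq X$, which has the following properties. It has at most countably many algebraic fibres. If $r\geq2$, no $X_t$ with $t\ne0,\infty$ is algebraic. If $\kappa(X)=0$, then $a(X_t)=c(X)$ for all but countably many $t$, and all fibres are K\"ahler for one Ricci-flat metric, which is flat if $X$ is.
\end{itemize}
\end{thrm}

Put $k=\dim B$, $m=\dim X-k$ and $c=c(X)$. Let $B^\circ\subset B_{\rm reg}$ be the set of regular values of $f$, and let $X^\circ=f^{-1}(B^\circ)$. The fibres over $B^\circ$ are denoted by $F_b$. A K\"ahler form $\omega$ on $X$ determines, by Yau's theorem, Ricci-flat forms $\omega_b\in[\omega|_{F_b}]$ which depend smoothly on $b$. Let $\theta$ be the Fubini--Study form of the pluricanonical embedding of $B$, and also its pull-back to $X$.

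\subsection{Vertical polyvector fields}\label{vertical}

In this subsection $\omega$ is any K\"ahler form. We use only that $f$ is a surjection with connected fibres onto a normal projective variety, and that $K_X$ is torsion over small open subsets of $B$.

A polyvector field is {\it vertical} if it is tangent to the fibres $F_b$. Let $\cV^q$ be the coherent sheaf on $B$ whose sections over $U$ are the vertical holomorphic $q$-vector fields on $f^{-1}(U)$. Put $\Pi=H^0(B,\cV^2)$. The following is a case of Takegoshi's theory \cite[\S\S4--5]{Tak}. We recall the argument because we need verticality.

\begin{predl}\label{takegoshi}
For $q\ge1$, the map $w\mapsto w\ct\omega^q$ is an isomorphism $\cV^q\to R^qf_*\cO_X$.
\end{predl}
\begin{proof}
On $F_b$ the class of $w\ct\omega^q$ is that of the parallel form $w\ct\omega_b^q$. This gives injectivity.

Let $U\subset B$ be a Stein open set such that $K_X$ is torsion on $X_U=f^{-1}(U)$. Then $K_X^{-1}$ has a flat metric on $X_U$. Let $\psi\geq1$ be the pull-back of a smooth strictly plurisubharmonic exhaustion of $U$. The K\"ahler metric $\tilde\omega=\omega+\sqrt{-1}\partial\bar\partial\psi^2$ is complete.

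View a $\bar\partial$-closed $(0,q)$-form $u$ on $X_U$ as a $K_X^{-1}$-valued form of type $(\dim X,q)$. It is square integrable for a weight $e^{-\chi(\psi)}$ with $\chi$ convex and $\chi'>0$. Let $h$ be its harmonic projection. The difference $u-h$ lies in the closure of the image of $\bar\partial$. It is exact, because $H^q(X_U,\cO)=H^0(U,R^qf_*\cO_X)$ is Hausdorff.

Write $h=w\ct\tilde\omega^q$. The Bochner--Kodaira--Nakano inequality gives $D'^*h=0$ and $\langle[\sqrt{-1}\partial\bar\partial\psi,\Lambda]h,h\rangle=0$. The first equation says that $w$ is holomorphic. The second says that $w$ lies in $\Lambda^q\Ker\partial\bar\partial\psi$, so $w$ is vertical. Hence $h=w\ct\omega^q$.
\end{proof}

A class $\xi\in H^1(B,\cV^1)$ defines a class in $H^1(X,T_X)$, which we denote by the same letter.

\begin{cor}\label{decomposition}
The map $f^*$ identifies $H^2(B,\cO_B)$ with the space of conjugates of horizontal forms, and
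\[
\Pi\oplus H^1(B,\cV^1)\to H^2(X,\cO_X)/f^*H^2(B,\cO_B),\qquad(\pi,\xi)\mapsto\pi\ct\omega^2+\xi\ct\omega,
\]
is an isomorphism. In particular, its source has dimension $d$, and $\dim\Pi=r$.
\end{cor}
\begin{proof}
Let $\nu\colon\hat B\to B$ be a projective resolution, and let $\hat f\colon\hat X\to\hat B$ be a K\"ahler resolution of the induced map. Over any open set, $\hat f^*$ is injective on Dolbeault cohomology: a multiple of $u\mapsto\hat f_*(u\wedge\hat\omega^m)$ is a left inverse, where $\hat\omega$ is a K\"ahler form on $\hat X$. So $R^q\nu_*\cO_{\hat B}$ embeds in $R^qf_*\cO_X$. For $q>0$ the first sheaf is torsion, and the second is torsion-free by Proposition~\ref{takegoshi}. Thus $R^q\nu_*\cO_{\hat B}=0$ and $H^2(B,\cO_B)=H^2(\hat B,\cO_{\hat B})$. This gives the first claim.

The Leray spectral sequence gives a two-step filtration of the target, whose graded pieces embed in $H^0(B,R^2f_*\cO_X)$ and $H^1(B,R^1f_*\cO_X)$. By Proposition~\ref{takegoshi}, our map induces isomorphisms of $\Pi$ and $H^1(B,\cV^1)$ onto these two spaces. Finally, on $F_b$ the class $\pi\ct\omega^2+\xi\ct\omega$ restricts to $\pi\ct\omega_b^2$, which for general $b$ vanishes only if $\pi=0$.
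\end{proof}

\subsection{The symplectic directions}

From now on we choose $\omega$ so that its class is the $(1,1)$-part of a class $\gamma\in H^2(X,\Q)$. This is possible because $H^2(X,\Q)$ is dense in $H^2(X,\R)$.

If $T_X=\cF\oplus\cE$ with both summands integrable, then $X$ is covered by {\it product charts}. These are products of polydiscs $U'\times U''$ in which $\cF=T_{U'}$ and $\cE=T_{U''}$. We write $p$ for the projection onto $\cF$, and put $\sigma_\cF=\sigma(p\,\cdot,p\,\cdot)$.

\begin{predl}\label{splitting}
There are a decomposition $T_X=\cF\oplus\cE$ into integrable holomorphic subbundles and a smooth $(1,1)$-form $\eta$ on $X$ with the following properties.
\begin{itemize}
\item[(1)] Along $F_b$, the bundle $\cF$ is spanned by the images of all $\pi\in\Pi$, and $\cE\cap T_{F_b}$ is its $\omega_b$-orthogonal complement in $T_{F_b}$.
\item[(2)] For every $\sigma\in H^0(X,\Omega^2)$, the forms $\sigma$ and $\sigma_\cF$ have the same restriction to $F_b$.
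\item[(3)] In a product chart, $f$ factors through $U''$, the form $\eta$ is pulled back from a Ricci-flat K\"ahler form on $U'$, and each $\pi\in\Pi$ comes from a parallel bivector on $U'$. The form $\omega_b$ is the sum of $\eta$ and a K\"ahler form on the fibre of $U''\to B$.
\end{itemize}
\end{predl}
\begin{proof}
{\bf Step 1.} This step follows the idea of \cite[\S2]{DPPT}. Let $\pi_1,\dots,\pi_r$ be a basis of $\Pi$, and let $\sigma_j$ be the holomorphic $2$-form with $[\bar\sigma_j]=[\pi_j\ct\omega^2]$. Then $\bar\sigma_j|_{F_b}=\pi_j\ct\omega_b^2$, since both sides are parallel. The holomorphic endomorphism $\Theta=\sum\pi_j\circ\sigma_j$ of $T_X$ has constant characteristic polynomial. Hence $T_X=\cF\oplus\cE$, where $\Theta$ is invertible on $\cF$ and nilpotent on $\cE$.

Along $F_b$, the image of $\Theta$ lies in $\sum\im\pi_j\subset T_{F_b}$. The restriction of $\Theta$ to $T_{F_b}$ is a non-zero multiple of $\sum\pi_j\pi_j^*$. This gives (1). By Corollary~\ref{decomposition}, the restrictions of $2$-forms to $F_b$ are spanned by those of the $\sigma_j$, and this gives (2).

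The bundle $\cF$ is parallel on each $F_b$, so it is integrable. The holomorphic forms $(\sigma_j)_\cF$ are closed, and over $B^\circ$ their common kernel is $\cE$. So $\cE$ is integrable.

{\bf Step 2.} On $X^\circ$ put $\eta=\omega_b(p\,\cdot,p\,\cdot)$. Take a product chart, with coordinates $x$ on $U'$. Each $F_b$ is locally a Riemannian product along $\cF$ and $\cE\cap T_{F_b}$. Therefore
\[
\eta=\sqrt{-1}\sum g_{i\bar j}(x,b)\,dx_i\wedge d\bar x_j,
\]
and $\log\det(g_{i\bar j})$ is pluriharmonic in $x$. We claim that $g_{i\bar j}$ does not depend on $b$.

The projection $p$ acts on $H^1(X,\Omega^1)$, compatibly with restriction to $F_b$. So $[\eta|_{F_b}]$ is the restriction of the fixed class $p^*[\omega]$. Let $u$ be a real tangent vector to $B^\circ$ at $b$, and let $\tilde u$ be a lift of $u$ to $\cE$ along $F_b$. The form
\[
\dot\eta=(\tilde u\ct d\eta)|_{F_b}=\sqrt{-1}\sum u(g_{i\bar j})\,dx_i\wedge d\bar x_j
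\]
represents the Gauss--Manin derivative of $[\eta|_{F_b}]$, so it is exact. Its trace is locally $u(\log\det(g_{i\bar j}))$. Thus the trace is a pluriharmonic function on $F_b$, hence a constant. A closed $(1,1)$-form with constant trace is harmonic. So $\dot\eta=0$, which proves the claim.

{\bf Step 3.} In any product chart $f$ factors through $U''$, because $\cF$ is vertical. The chart therefore meets $X^\circ$ in the product of $U'$ with a connected dense open subset of $U''$. By Step 2, $\eta$ is pulled back from $U'$ there, so it extends smoothly to $X$.

The form $(\sigma_j)_\cF$ is closed and its kernel contains $\cE$, so it is pulled back from $U'$ as well. It is parallel there, and its conjugate is $\pi_j\ct\eta^2$. This gives (3).
\end{proof}

\subsection{Construction of the family}\label{construction}

We first rotate. For $\pi\in\Pi$ put $\phi_\pi=\pi\circ\eta$ and
\[
T^{0,1}_\pi=\{w+\phi_\pi w\ |\ w\in T^{0,1}X\}\subset TX\otimes\C.
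\]
In a product chart this is the sum of $T^{0,1}U''$ and a parallel subbundle of $TU'\otimes\C$. The latter is maximal isotropic for the metric of $U'$, because $\pi$ is skew. So it defines a parallel orthogonal complex structure on $U'$.

We obtain an integrable complex structure $J_\pi$ on $X$, and we write $X_\pi=(X,J_\pi)$. Since $T^{0,1}_\pi$ depends holomorphically on $\pi$, these manifolds form a family $\mathcal Y\to\Pi$. The map $f$ is holomorphic on $\mathcal Y$, and $(F_b,J_\pi)$ is K\"ahler for the Riemannian metric of $\omega_b$.

\begin{lemma}\label{transport}
Let $\rho_\pi\colon T^{1,0}X\to T^{1,0}X_\pi$ be the projection along $T^{0,1}_\pi$.
\begin{itemize}
\item[(1)] The bundle $K_{X_\pi}$ is torsion over small open subsets of $B$.
\item[(2)] The map $\rho_\pi$ identifies $\cV^1$ with the corresponding sheaf for $X_\pi$. For a local section $v$ of $\cV^1$, the fields $\rho_\pi v$ form a holomorphic vector field $\hat v$ on the corresponding open subset of $\mathcal Y$. These fields commute with each other.
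\end{itemize}
\end{lemma}
\begin{proof}
In a product chart, the isomorphism $\rho_\pi$ is parallel on $U'$ and is the identity on $U''$.

A trivialisation of a power of $K_X$ over an open subset of $B$ is parallel along each $F_b$. In a product chart it is therefore the product of a parallel tensor on $U'$ and a holomorphic tensor on $U''$. The map $\rho_\pi$ preserves this description, which gives (1).

Similarly, vertical holomorphic vector fields are parallel along each $F_b$. So they are exactly the fields which in product charts have the form $\sum h_ie_i+v''$. Here the $h_i$ are holomorphic functions on $U''$, the $e_i$ are parallel $(1,0)$-fields on $U'$, and $v''$ is a vertical holomorphic field on $U''$. The same description holds on $X_\pi$, and $\rho_\pi$ preserves it.

Each $e_i$ commutes with the fields $\partial/\partial\bar x_j+\phi_\pi(\partial/\partial\bar x_j)$, because $e_i$ and $\phi_\pi$ are parallel. It also commutes with the antiholomorphic coordinate fields on $U''$ and on $\Pi$. So $e_i$, as a derivation, preserves holomorphic functions on $\mathcal Y$. This means that $\hat v$ is holomorphic. Finally, parallel vector fields on $F_b$ commute.
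\end{proof}

Now we reglue. Put $W=\Pi\oplus H^1(B,\cV^1)\simeq\C^d$. Choose a finite Stein cover $\{U_i\}$ of $B$, and \v Cech cocycles $v_{ij}(\xi)$ which represent the classes $\xi\in H^1(B,\cV^1)$ and depend linearly on $\xi$. The fields $\hat v_{ij}(\xi)$ are complete, since they preserve the compact fibres of $\mathcal Y\to B\times\Pi$. They commute, so the automorphisms $\exp\hat v_{ij}(\xi)$ satisfy the cocycle condition.

Glue the manifolds $\mathcal Y|_{U_i}\times H^1(B,\cV^1)$ by these automorphisms. The result is a family
\[
\cX\to W,\qquad X_0=X,
\]
together with a holomorphic map $\cX\to B$. For $s=(\pi,\xi)$, the induced map $f_s\colon X_s\to B$ is isomorphic to $X_\pi\to B$ locally over $B$. By Lemma~\ref{transport}, Subsection~\ref{vertical} applies to $f_s$ whenever $X_s$ is K\"ahler, with the same sheaf $\cV^1$. The Kodaira--Spencer class at $s$ of a direction $(0,\dot\xi)$ is $\pm\dot\xi$.

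Fix a ball $S\subset W$ around $0$ over which all fibres are K\"ahler.

\subsection{Algebraic points in the family}

\begin{lemma}\label{fibrewise}
Let $\alpha$ be a K\"ahler class on $(F_b,J_\pi)$. In the family of complex structures on $F_b$ parametrised by $\Pi$, the section $\alpha^{0,2}$ has injective derivative at $\pi$. Consequently, $(F_b,J_\pi)$ is algebraic for at most countably many $\pi$.
\end{lemma}
\begin{proof}
The subbundles $T^{0,1}_\pi|_{F_b}\cap(TF_b\otimes\C)$ are parallel and isotropic, and they form an immersed family. So their derivative in a non-zero direction is the composition of the K\"ahler form of $(F_b,J_\pi)$ with a non-zero parallel bivector. Its contraction with $\alpha$ is non-zero by Lemma~\ref{parallel}. Hence each of the countably many rational classes is K\"ahler only at isolated points of $\Pi$.
\end{proof}

\begin{predl}\label{dense}
The set of $s\in S$ with $X_s$ algebraic is at most countable and is dense.
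\end{predl}
\begin{proof}
By Corollary~\ref{decomposition}, the spaces $H^2(X_s,\cO)/f_s^*H^2(B,\cO_B)$ form a holomorphic vector bundle $\mathcal Q$ of rank $d$ on $S$. Let $\alpha$ be a K\"ahler class on $X_s$. We claim that $s$ is a non-degenerate zero of $\alpha^{0,2}$, viewed as a section of $\mathcal Q$.

Consider the derivative in a non-zero direction $(\dot\pi,\dot\xi)$. If $\dot\pi\neq0$, its restriction to a fibre of $f_s$ is non-zero by Lemma~\ref{fibrewise}, whereas classes from $B$ restrict to zero. If $\dot\pi=0$, the derivative is $\pm\dot\xi\ct\alpha$, which is non-zero in $\mathcal Q_s$ by Corollary~\ref{decomposition}. Since $\dim S=d$, the claim follows.

Applying the claim to rational K\"ahler classes gives countability. For density, take a rational class $\alpha'$ close to $\alpha$. By the implicit function theorem, the corresponding section of $\mathcal Q$ vanishes at a point $s'$ close to $s$. On $X_{s'}$, the $(1,1)$-part of $\alpha'$ is K\"ahler and its $(2,0)$-part is horizontal. So $X_{s'}$ is algebraic by Lemma~\ref{projectivity}.
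\end{proof}

The last step is a relative version of Green's density argument \cite{Voi02}.

\subsection{The very general point of the family}

We first describe null subvarieties. Over a small ball $U\subset B^\circ$, the covers \eqref{BB} of the fibres $F_b$ form a family of products. The space $V$, the set of factors and the forms $\omega_A$, $\gamma_A$ do not depend on $b\in U$.

\begin{lemma}\label{null}
There is a subbundle $\mathcal Z\subset T_{X^\circ/B^\circ}$ of rank $c$ whose leaves are null subvarieties. Over each $U$ it is given by $V'\oplus\bigoplus_{i\in I}T_{M_i}$, with a fixed rational subspace $V'$ and a fixed set $I$. For very general $b$, every null subvariety of $F_b$ lies in a leaf of $\mathcal Z$.
\end{lemma}
\begin{proof}
Let $\mathcal K_b$ consist of the vectors of $T_{F_b}$ which lie in the kernel of every $2$-form on $X$. Write a $2$-form as $\sigma_\cF+\sigma'$, where $\sigma'$ restricts to zero on $F_b$. The kernels of the forms $\sigma_\cF$ cut out $\cE\cap T_{F_b}$. The kernel of $\sigma'$ is cut out in $T_{F_b}$ by holomorphic $1$-forms, namely the contractions of $\sigma'$ with lifts of tangent vectors of $B$. So $\mathcal K_b$ is a parallel subbundle.

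Say that a pair $(V',I)$, with $V'$ rational, is {\it null at $b$} if $V'$ is a complex subspace for the complex structure at $b$ and $V'\oplus\bigoplus_{i\in I}T_{M_i}$ lies in the lift of $\mathcal K_b$. A subvariety of a torus which is tangent to a linear subspace generates a subtorus tangent to that subspace. Hence every null subvariety of $F_b$ lies in the image of a leaf of a pair which is null at $b$.

Being null at $b$ is an analytic condition on $b$, and there are countably many pairs. So a pair which is null at a very general $b$ is null on all of $U$. Sums of null pairs are null, so there is a largest pair which is null on $U$. At a very general $b$ it gives the largest parallel subbundle of the lift of $\mathcal K_b$ with compact leaves. It therefore descends to $F_b$, and the resulting subbundles agree on overlaps.
\end{proof}

We shall use the following remark twice. The form $\gamma_A$ is rational, and it is non-degenerate because its $(1,1)$-part $\omega_A$ is positive. If a complex subspace $V'\subset V$ lies in the kernel of every $2$-form of $X$, then
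\begin{equation}\label{orthogonal}
\gamma_A(v,\cdot)=\omega_A(v,\cdot)\quad\text{for all }v\in V'.
\end{equation}
So such a $V'$ is rational if and only if its $\omega_A$-orthogonal complement is rational.

\begin{predl}\label{upper}
For very general $s\in S$ we have $a(X_s)\leq k+c$.
\end{predl}
\begin{proof}
We may assume $m\geq1$. By Lemma~\ref{semicontinuity}, it suffices to show that $S(\alpha,l)=S$ implies $l\leq k+c$. In that case $\alpha$ is of type $(1,1)$ on every $X_s$, and $\alpha=c_1(L)$ for a line bundle $L$ on $X$ with $H^0(X,L)\ne0$ and $\kappa(L)\geq l$. Differentiating at $0$, we get
\[
(\pi\circ\omega_b)\ct\alpha|_{F_b}=0\quad\text{and}\quad\xi\ct\alpha=0\qquad\text{for all }\pi\in\Pi,\ \xi\in H^1(B,\cV^1).
\]

For general $b$, Lemma~\ref{parallel} shows that $\alpha_b=(\alpha|_{F_b})^\sharp$ is semipositive. Let $\cN_b$ be its kernel, and let $\cN_b^\perp$ be the orthogonal complement of $\cN_b$ in $T_{F_b}$. By the same lemma, $\cF\subset\cN_b$ and $\kappa(L)\leq k+\operatorname{rk}\cN_b^\perp$.

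We claim that $\cN_b^\perp$ lies in the kernel of every $2$-form $\sigma$ on $X$. This suffices. Indeed, the torus part $\Ker\alpha_A$ of $\cN_b$ is rational, so that of $\cN_b^\perp$ is rational by \eqref{orthogonal}. The leaves of $\cN_b^\perp$ are then null subvarieties, and $\operatorname{rk}\cN_b^\perp\leq c$ for very general $b$.

Since $\cN_b^\perp\subset\cE$, the claim holds for $\sigma_\cF$. So we may assume that $\sigma$ restricts to zero on the fibres $F_b$, and hence that $k\geq1$. Let $db_1,\dots,db_k$ be a $\theta$-orthonormal coframe at $b$. Along $F_b$ write $\sigma=\sum db_j\wedge\tau_j$, where the $\tau_j$ restrict to holomorphic $1$-forms on $F_b$. For a real $(m-1,m-1)$-form $\Gamma$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int_X\sigma\wedge\bar\sigma\wedge\theta^{k-1}\wedge\Gamma=C\int_{B^\circ}\Big(\sum_j\int_{F_b}\sqrt{-1}\,\tau_j\wedge\bar\tau_j\wedge\Gamma\Big)\theta^k,\qquad C\neq0.
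\end{equation}
Let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $\alpha_b$. Their sum $\lambda$ is determined by cohomology, so it does not depend on $b$. Represent $\alpha$ by a closed $(1,1)$-form and take
\[
\Gamma=\lambda\,\omega^{m-1}-(m-1)\,\alpha\wedge\omega^{m-2}.
\]
When $\Gamma$ is integrated over $F_b$ against a parallel form, we may replace $\omega$ by $\omega_b$ and $\alpha$ by $\alpha_b$. This turns $\Gamma$ into $(m-1)!*\alpha_b$. Diagonalising $\alpha_b$, we find two things for a holomorphic $1$-form $\tau$ and a holomorphic vector field $v$ on $F_b$. First, $\int\sqrt{-1}\,\tau\wedge\bar\tau\wedge\Gamma$ is a positive multiple of $\sum\lambda_i|\tau(\partial/\partial z_i)|^2$, where $\partial/\partial z_i$ is a unitary eigenframe. Second,
\begin{equation}\label{swap}
\int_{F_b}\tau\wedge(v\ct\omega)\wedge\Gamma=\int_{F_b}\tau\wedge(v\ct\alpha)\wedge\omega^{m-1}.
\end{equation}

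By Corollary~\ref{decomposition}, $[\bar\sigma]=[\xi\ct\omega]+[\bar\sigma_0]$ for some $\xi\in H^1(B,\cV^1)$ and some horizontal $\sigma_0$. Note that $\bar\sigma_0\wedge\theta^{k-1}=0$. Use a partition of unity on $B$ to represent $\xi$ by a smooth $T_X$-valued form on $X$. Along $F_b$ this form is $\sum d\bar b_j\otimes v_j$, with holomorphic vector fields $v_j$ on $F_b$. Stokes' theorem, Fubini's theorem and \eqref{swap} now give
\[
\int_X\sigma\wedge\bar\sigma\wedge\theta^{k-1}\wedge\Gamma=\int_X\sigma\wedge(\xi\ct\omega)\wedge\theta^{k-1}\wedge\Gamma=\int_X\sigma\wedge(\xi\ct\alpha)\wedge\theta^{k-1}\wedge\omega^{m-1}=0.
\]
So the continuous non-negative integrand on the right of \eqref{fubini} vanishes. This means that every $\tau_j$ vanishes on $\cN_b^\perp$, and the claim is proved.
\end{proof}

\subsection{The lower bound}

In this subsection the family is arbitrary. The idea is to divide its fibres by a foliation complementary to $\mathcal Z$, and to show that the quotients are algebraic.

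\begin{predl}\label{lower}
In any family with $X_0=X$ we have $a(X_s)\geq k+c$ for all $s$ near $0$.
\end{predl}
\begin{proof}
{\bf Step 1: the Iitaka fibration persists.} By Levine's theorem, the pluricanonical map defining $f$ extends to the nearby fibres. The extended maps have rank at most $k$, since $c_1^{k+1}=0$. Fix $b_0\in B^\circ$, and compose them with a linear projection which gives coordinates on $B$ at $b_0$.

This exhibits a neighbourhood of $F_{b_0}$ in the total space as a family $F_{s,b}$, with $(s,b)$ near $(0,b_0)$. By the rank condition, the pluricanonical maps are constant on each $F_{s,b}$. So the $F_{s,b}$ are fibres of the Iitaka fibration $f_s\colon X_s\to B_s$, and $\dim B_s=k$. Their covers \eqref{BB} form a family of products. Let $J=J_{s,b}$ be the complex structure on $V$, and put $J_0=J_{0,b_0}$.

{\bf Step 2: two applications of the invariant cycle theorem.} Let $(V',I)$ be the pair of Lemma~\ref{null}. Let $e$ be the $\omega_A$-orthogonal projector onto $V'$. It is rational by \eqref{orthogonal}. The component of $\omega_b$ along $\mathcal Z$ is a parallel form on $F_b\subset X$, defined for all $b\in B^\circ$, and its class is locally constant. So its class is the restriction of some $\beta\in H^2(X,\R)$. We have $\beta_A=\omega_A(e\,\cdot,\cdot)$. The component of $\beta$ on $M_i$ is K\"ahler for $i\in I$ and zero otherwise.

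Let $H=\{\alpha_A\ |\ \alpha\in H^2(X,\R)\}$, and put $\Sigma=\omega_A^{-1}H\subset\operatorname{End}V$. This space contains $1$ and $e$, and its elements are self-adjoint for $\omega_A$. For $\alpha,\alpha'\in H^2(X,\R)$ consider the skew form
\[
\alpha_A\omega_A^{-1}\alpha'_A+\alpha'_A\omega_A^{-1}\alpha_A .
\]
It defines a parallel $2$-form on every $F_b$, independent of the choice of the cover, with locally constant class. So it belongs to $H$. Thus $xy+yx\in\Sigma$ for all $x,y\in\Sigma$.

{\bf Step 3: the projector $e$ commutes with every $J$.} Let $R$ be the algebra generated by $\Sigma$. It is also generated by all $h^{-1}h'$ with $h,h'\in H$ and $h$ non-degenerate. The space $H$ is the image of a morphism of Hodge structures from $H^2(X_s,\R)$, so it is preserved by the rotations $\exp(tJ)$. Hence $\ad J$ is a derivation of $R$. It preserves the ideal $ReR$, because $[J,e]=[J,e]e+e[J,e]$.

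The operator $\ad J$ is semisimple with eigenvalues $0,\pm2\sqrt{-1}$. So its rank on $ReR$ is $-\frac14\operatorname{tr}\big((\ad J)^2|_{ReR}\big)$, which is a continuous function of $(s,b)$. It remains to check that this rank is zero for $J_0$.

Write $\Sigma=\Sigma^+\oplus\Sigma^-$, where $\Sigma^+$ commutes and $\Sigma^-$ anticommutes with $J_0$. The elements of $\Sigma^-$ come from real parts of holomorphic $2$-forms on $X$. So their common kernel $K$ is a complex subspace containing $V'$. For $x\in\Sigma^+$ and $y\in\Sigma^-$ we have $xy+yx\in\Sigma^-$, and therefore $yxK=0$. Thus $R$ preserves $K$ and acts on it $J_0$-linearly. By self-adjointness $R$ also preserves $K^\perp$, and $e$ vanishes on $K^\perp$. So every element of $ReR$ commutes with $J_0$.

{\bf Step 4: the quotient.} By Step 3, the subbundle $\cN=\Ker e\oplus\bigoplus_{i\notin I}T_{M_i}$ is holomorphic on every cover $\widetilde F_{s,b}$. Its leaves are compact of dimension $l=m-c$. They are the fibres of a proper submersion defined on the whole family of covers. For $(s,b)$ near $(0,b_0)$, the $(1,1)$-part of $\beta$ on $\widetilde F_{s,b}$ is represented by a semipositive form with kernel $\cN$. In particular, $\cN$ is the kernel of $(\beta^{1,1})^\sharp$, so it descends to $F_{s,b}$.

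Fix $s$. We claim that the general leaves of $\cN$ are fibres of a dominant meromorphic map $g_s\colon X_s\dashrightarrow Y_s$ through which $f_s$ factors, where $Y_s$ is a compact K\"ahler manifold of dimension $k+c$. If $l=0$, take $Y_s=X_s$.

Otherwise, let $N$ be a general leaf. It is a fibre of a proper submersion defined on an open subset of $X_s$. So the Douady space of $X_s$ is smooth of dimension $k+c$ at $N$. By Fujiki's theorem, its component through $N$ has a compact K\"ahler model $Y_s$. The universal family maps onto $X_s$ and is generically finite over it. A general member $N'$ is a connected submanifold homologous to $N$. For a K\"ahler form $\omega_s$ on $X_s$, we therefore have
\[
\int_{N'}c_1(K_{X_s})\wedge\omega_s^{l-1}=\int_{N'}\beta\wedge\omega_s^{l-1}=0.
\]
The first equality to zero shows that $f_s$ contracts $N'$. The second shows that $N'$ is a leaf of $\cN$ whenever it lies in one of the $F_{s,b}$. So the universal family has degree one over $X_s$, which proves the claim.

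{\bf Step 5: the quotient is algebraic.} Choose $\omega_s$ smoothly in $s$. Let $P_s$ and $Q_s$ be the projectors \eqref{projector} on $H^0(X_s,\Omega^2)$ for $g_s$ and for $X_s\dashrightarrow\hat B_s$. On the family of covers, they are computed by integration along the leaves of $\cN$ and along the fibres $\widetilde F_{s,b}$. A holomorphic form is determined by its restriction to an open set. So $P_s$ and $Q_s$ depend continuously on $s$, and their ranks are constant.

We have $\im Q_s\subset\im P_s$. For $s=0$, the kernel of a form in $\im P_0$ contains both $\cN$ and $\mathcal Z$, so the form is horizontal. Hence $\im Q_s=\im P_s$ for $s=0$, and therefore for all $s$ near $0$. Thus every holomorphic $2$-form on $Y_s$ comes from $\hat B_s$. Apply Lemma~\ref{projectivity} to a rational class close to a K\"ahler class on $Y_s$. It shows that $Y_s$ is projective, so $a(X_s)\geq k+c$.
\end{proof}

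\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
(1) By Proposition~\ref{lower}, the set of $s$ with $a(X_s)\geq k+c$ has non-empty interior. Suppose that a ball in the base meets this interior. By Lemma~\ref{semicontinuity} and Baire's theorem, one of the sets $S(\alpha,k+c)$ of that ball has an interior point, so it is the whole ball. The interior is therefore closed, and it is the whole base.

(2) Combine (1) with Propositions~\ref{dense} and~\ref{upper}.

(3) Take $0\neq\pi\in\Pi$. By Proposition~\ref{splitting}, $\phi=\phi_\pi$ has constant rank, and $T^{0,1}X=\Ker\phi\oplus\overline{\im\phi}$. For $t\neq0$ we have
\[
T^{0,1}_{t\pi}=\Ker\phi\oplus\{t^{-1}w+\phi w\ |\ w\in\overline{\im\phi}\}.
\]
This expression extends holomorphically to $t=\infty$. In product charts the limit is still parallel and isotropic on $U'$. So the manifolds $X_{t\pi}$ extend to a family over $\CP^1$.

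If $X_{t\pi}$ is algebraic, then so is its submanifold $(F_b,J_{t\pi})$. By Lemma~\ref{fibrewise}, this happens only for $t\pi$ in a fixed countable subset of $\Pi$. If $r\geq2$, we choose the line $\C\pi$ to miss the non-zero points of that subset.

Now let $k=0$. Then $W=\Pi$, and all fibres are K\"ahler for the Ricci-flat metric of the class $[\omega]$. If $X$ is covered by a torus, this metric is flat. By (2) we may choose $\pi\in S$ so that, in addition, $a(X_\pi)=c$. By Lemma~\ref{semicontinuity}, the set of $t\in\CP^1$ with $a(X_{t\pi})>c$ is then a countable union of finite sets. For all other $t$ we have $a(X_{t\pi})=c$ by (1).
\end{proof}

\begin{cor}\label{criterion}
Let $X$ be a compact K\"ahler manifold with semiample canonical bundle. The following conditions are equivalent:
\begin{itemize}
\item[(1)] $X$ has arbitrarily small non-algebraic deformations;
\item[(2)] some holomorphic $2$-form on $X$ is not horizontal;
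\item[(3)] either $\kappa(X)=0$ and $h^{2,0}(X)\ne0$, or $\kappa(X)\geq1$ and $H^{2,0}(X)\cdot c_1(X)^{\kappa(X)-1}\neq0$.
\end{itemize}
\end{cor}
\begin{proof}
We have $k+c=\dim X$ if and only if the general fibre of $f$ is null, that is, if and only if $d=0$. So Theorem~\ref{main} shows that (1) and (2) are equivalent. A singular base causes no difficulty, since it can be resolved.

The equivalence of (2) and (3) is clear if $k=0$ or $m=0$, so let $k,m\geq1$. A horizontal form $\sigma$ satisfies $\sigma\wedge\theta^{k-1}=0$. Conversely, suppose that $\sigma\wedge\theta^{k-1}$ is exact. If $m\geq2$, then $\int\sigma\wedge\bar\sigma\wedge\theta^k\wedge\omega^{m-2}=0$, so $\sigma$ restricts to zero on the fibres $F_b$. For $m=1$ this is automatic. Now \eqref{fubini} with $\Gamma=\omega^{m-1}$ shows that $\sigma$ is horizontal.
\end{proof}

The density statement in Theorem~\ref{main}(2) gives the following.

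\begin{cor}
Every compact K\"ahler manifold with semiample canonical bundle has arbitrarily small projective deformations.
\end{cor}

\section{Examples}\label{examples}

For flat manifolds, $c(X)$ can be read off from the character table. Let $X=T/G$, where a finite group $G$ acts freely on a complex torus $T$. Let $m_\chi$ be the multiplicity of an irreducible character $\chi$ in the complex representation $T_0T$. Call a character occurring in $T_0T$ {\it isolated} in either of two cases: $\chi\neq\bar\chi$ and $m_{\bar\chi}=0$; or $\chi$ is the character of a real representation and $m_\chi=1$.

\begin{predl}
The smallest algebraic dimension of a K\"ahler deformation of $T/G$ is $\sum m_\chi\,\chi(1)$. The sum is over those $\chi$ all of whose Galois conjugates occurring in $T_0T$ are isolated.
\end{predl}
\begin{proof}
We must find the largest subtorus tangent to the common kernel $K$ of the invariant $2$-forms. The space $K$ is preserved by $G$ and by its centraliser, so it is a sum of isotypic components.

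An invariant form pairs the component of $\chi$ only with that of $\bar\chi$. For $\chi=\bar\chi$, the invariant $2$-forms on that component form a space isomorphic to $\Lambda^2\C^{m_\chi}$ in the orthogonal case, and to $\operatorname{Sym}^2\C^{m_\chi}$ in the symplectic case. So $K$ is the sum of the isolated components.

It follows that $K\otimes_\R\C\subset H_1(T,\C)$ is the sum of the isotypic components of the isolated characters and their complex conjugates. Its largest rational subspace is the intersection of its Galois conjugates. This is again a sum of isotypic components, so it is tangent to a subtorus, of the stated dimension.
\end{proof}

Consider the two series of flat manifolds with $b_1=0$ in \cite[\S3]{Rog}. In the dihedral examples, $T_0T$ is the sum of the two-dimensional representation of the dihedral group of order $8$ and at least two copies of a real linear character. So the smallest algebraic dimension of a deformation is exactly $2$. The quaternionic doubles are holomorphically symplectic, so $c=0$. They deform to flat K\"ahler manifolds with $b_1=0$ and without non-constant meromorphic functions.

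We finish with three remarks on the sharpness of Theorem~\ref{main}.

\begin{itemize}
\item[(1)] {\it The dimension $d$ is optimal.} Let $X$ be projective, and consider any family with $X_0=X$. By the proofs of Proposition~\ref{lower} and Corollary~\ref{criterion}, the conjugates of horizontal forms form a holomorphic subbundle of corank $d$ in $H^2(X_s,\cO)$ near $0$. (For $k\geq1$ it is the kernel of multiplication by $c_1^{k-1}$.) Fix an ample class $\alpha$ on $X$. The condition that $\alpha^{0,2}$ lies in this subbundle is given by $d$ equations. By Lemma~\ref{projectivity}, it implies that $X_s$ is algebraic for $s$ near $0$. So any family over a base of dimension greater than $d$ has uncountably many algebraic fibres.

\item[(2)] {\it The condition $d\geq1$ does not give a K\"ahler family over $\CP^1$ with a non-algebraic fibre.} Let $X$ be a minimal projective surface with $\kappa=1$ and $p_g>0$. Then $d=p_g$ and $r=0$. In a K\"ahler family over $\CP^1$ containing $X$, the intersection form polarises the variation of Hodge structures on $c_1^\perp/c_1$, which is therefore constant. So $H^{2,0}(X_t)$ is the graph of a linear map $H^{2,0}(X)\to\C c_1$ that depends holomorphically on $t$. This map must be zero. An ample class on $X$ then stays of type $(1,1)$ and has positive square, so every $X_t$ is algebraic.

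\item[(3)] {\it The hypothesis on $K_X$ cannot be weakened to $\kappa(X)\geq0$.} Let $X$ be the blow-up of an abelian threefold along a smooth curve which generates it. Then $\kappa(X)=0$ and $h^{2,0}(X)=3$. By Kodaira's stability theorem, the exceptional ruled surface persists in any small deformation $X_s$. It remains projective, and its image generates the Albanese torus of $X_s$, which is therefore algebraic. The Albanese map has degree one, so $X_s$ is algebraic.
\end{itemize}

\end{document}
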